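\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\bP{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cX{\mathcal X}
\def\Si{\Sigma}
\def\lra{\longrightarrow}
\def\wt#1{\widetilde{#1}}
\def\wh#1{\widehat{#1}}
\def\Mor{\textnormal{Mor}}
\def\Spf{\textnormal{Spf}\,}
\def\Span{\textnormal{Span}}
\def\pr{\textnormal{pr}}

\begin{document}

\title{On the Density of Rational Curves in Calabi-Yau\\
Complete Intersections over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
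\noindent
The classical constructions of infinitely many rational curves on Calabi-Yau complete intersections apply to very general equations, and so give no information over number fields. We show that, for every number field, every dimension $n\ge3$, and every multidegree, rational curves are Zariski dense in $100\%$ of Calabi-Yau complete intersections. In particular, these varieties satisfy Lang's conjecture on the special set. The curves are smooth and have normal bundle $\cO^{\oplus(n-3)}\oplus\cO(-1)^{\oplus2}$. The result follows from a general criterion: one suitably nondegenerate nodal rational curve, in one fiber of a family over an affine space, forces rational curves to be dense in almost all fibers over a number field.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Rational Curves and Complete Intersections}

The {\tt special set} of a projective variety $X$ in characteristic zero is the Zariski closure of the union of the images of all nonconstant rational maps from abelian varieties to~$X$. It contains every rational curve in~$X$. A conjecture of Lang~\cite{La} predicts that the special set is all of~$X$ unless $X$ is of general type. A basic test case is provided by smooth complete intersections
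$$X_F=\{F_1=\ldots=F_c=0\}\subset\bP^{n+c},\qquad \deg F_j=d_j\ge2,\qquad d_1+\ldots+d_c=n+c+1;$$
see~\cite{V} for a discussion of the hypersurface case. These varieties have trivial canonical bundle. For $n\ge3$, they have Picard number one.

Rational curves in $X_F$ are expected to move in families of dimension $n-3$. We call a curve $\Gamma\cong\bP^1$ embedded in a smooth $n$-fold {\tt balanced} if its normal bundle is
$$\cO^{\oplus(n-3)}\oplus\cO(-1)^{\oplus2}.$$
Balanced curves of bounded degree sweep out a subset of codimension at least two. Thus, infinitely many degrees are needed to obtain a dense set.

Clemens~\cite{Cl} constructed balanced curves of arbitrarily large degree on a very general quintic threefold, and Katz~\cite{Ka} obtained every degree. The other complete-intersection threefolds are treated in~\cite{EJS} and~\cite{Kl}. Ran~\cite{R} has constructed balanced curves of large degree on very general Calabi-Yau hypersurfaces, and on some other complete intersections, in every dimension.

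These arguments deform curves out of a special variety. In each degree, they exclude a proper closed subset of the space of equations. The union of the excluded subsets could contain every equation with algebraic coefficients. Specialization does not remove the difficulty, since infinitely many curves can specialize to multiple covers of finitely many.

In this paper, we prove density over number fields. Let $K$ be a number field with ring of integers~$\cO_K$. For $H>0$, consider the elements of $\cO_K^N$ whose coordinates have absolute value at most~$H$ under every embedding $K\lra\C$. A property holds for {\tt almost all} elements of $\cO_K^N$ if the proportion of these elements that have it tends to~$1$ as $H\lra\infty$.

\begin{thm}\label{ci_thm}
Suppose $K$ is a number field, $n\ge3$, and $d_1,\ldots,d_c\ge2$ are integers with sum $n+c+1$. For almost all tuples $F=(F_1,\ldots,F_c)$ of forms of these degrees with coefficients in~$\cO_K$, the complete intersection $X=X_F$ has the following properties:
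\begin{enumerate}
\item[(1)] the union of the balanced curves in $X_{\overline K}$ is Zariski dense;
\item[(2)] for some prime $p$ and some embedding $K\lra\Q_p$, the $\Q_p$-points of the balanced curves defined over~$\Q_p$ are dense in a nonempty open subset of $X(\Q_p)$.
\end{enumerate}
\end{thm}

{\it Remark:} The theorem leaves out a set of equations of density zero. We do not prove Lang's conjecture for every smooth Calabi-Yau complete intersection.

\subsection{Nodal Rational Curves in Families}\label{loops_subs}

Let $\Si$ be the curve obtained from $\bP^1$ by identifying $0$ with~$\infty$. It is defined over~$\Z$ and has arithmetic genus one. We denote its node by~$o$ and its normalization by $\nu\colon\bP^1\lra\Si$.

Suppose $E$ is a vector bundle on~$\Si$ such that $\nu^*E$ is trivial. The {\tt holonomy} of~$E$ is the automorphism $A$ of the fiber $E|_o$ defined by
$$A\big(\eta(0)\big)=\eta(\infty)\qquad\forall~\eta\in H^0(\bP^1;\nu^*E).$$

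If $X$ is a smooth $n$-fold over a field~$k$ and $f\colon\Si\lra X$ is a closed embedding, the normal bundle $N_f$ is locally free of rank $n-1$. Put $V=N_f|_o$. There is a natural surjection from $N_f$ to the space $T^1\cong k$ of first-order deformations of the node. It defines a nonzero covector $\tau\in V^*$, up to scale.

\begin{dfn}\label{loop_dfn}
A closed embedding $f\colon\Si\lra X$ is a {\tt loop} if $\nu^*N_f$ is trivial. A loop with holonomy~$A$ is {\tt cyclic} if $\tau,\tau A,\ldots,\tau A^{n-2}$ is a basis of~$V^*$. It is {\tt nondegenerate} if it is cyclic and $A$ has two eigenvalues whose ratio is not a root of unity.
\end{dfn}

We use the same notions over~$\Z_p$, where $\tau$ is defined up to a unit.

\begin{thm}\label{main_thm}
Suppose $K\subset\C$ is a number field, $N\ge1$, and $\pi\colon\cX\lra\A^N_K$ is a smooth quasi-projective morphism of relative dimension $n\ge3$ with geometrically irreducible generic fiber. Suppose the fiber over some point of $\C^N$ contains a nondegenerate loop~$f$. If $n=3$, assume also that
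\begin{equation}\label{trans_e}
h^0(\Si;f^*T\cX)\le N.
\end{equation}
Then for almost all $s\in\cO_K^N$, the fiber $X=\pi^{-1}(s)$ has properties (1) and (2) of Theorem~\ref{ci_thm}.
\end{thm}

Condition~\eqref{trans_e} says that the nodal curve does not persist to first order in all directions of the base.

The proof of Theorem~\ref{main_thm} has a global part and a local part. Containing a loop is a condition of codimension at most one on~$s$. The proportion of $s\in\F_p^N$ that satisfy it is therefore at least of order~$1/p$, for $p$ in a set of primes of positive density. It follows that almost every fiber acquires a loop modulo some prime.

Near such a loop, we pass to the infinite cyclic cover of its formal neighborhood. This cover fibers over a $p$-adic polydisc, and the deck transformation induces an automorphism~$\Phi$ of the polydisc. The fibers that retain a given node lie over a hypersurface. An orbit of~$\Phi$ that meets this hypersurface twice gives a complete rational curve. We find many such orbits by interpolating the iterates of~$\Phi$.

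Several of these ingredients have earlier sources.
\begin{itemize}
\item Bogomolov, Hassett, and Tschinkel~\cite{BHT} introduced the strategy of finding extra curves modulo~$p$ and lifting unions of them. Li and Liedtke~\cite{LL} used copies of nodal curves to build rigid genus-zero stable maps. Both papers concern K3 surfaces.
\item The infinite chain of lines is familiar from the Tate curve. Complex neighborhoods of cycles of rational curves with flat normal bundle in surfaces are studied in~\cite{Koi}.
\item The interpolation theorem is due to Bell~\cite{Be} and Poonen~\cite{P}. A related $p$-adic method is applied to Zariski density in~\cite{ABR}.
\end{itemize}

In Section~\ref{ci_sec}, we construct nondegenerate loops in complete intersections and deduce Theorem~\ref{ci_thm} from Theorem~\ref{main_thm}. In Section~\ref{global_sec}, we reduce Theorem~\ref{main_thm} to a local statement, Proposition~\ref{local_prp}, which is proved in Section~\ref{local_sec}.

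\subsection{Some Special Cases}

A balanced curve in a threefold is infinitesimally rigid. Theorem~\ref{ci_thm} thus contains an arithmetic counterpart of Clemens' theorem.

\begin{crl}
Almost all threefolds over $\Q$ of each of the types
$$(5),\qquad(2,4),\qquad(3,3),\qquad(2,2,3),\qquad(2,2,2,2)$$
contain smooth infinitesimally rigid rational curves over $\overline\Q$ of unbounded degree. These curves are not contained in any finite union of surfaces.
\end{crl}

For $n=2$, every K3 surface over $\overline\Q$ contains infinitely many rational curves, by work culminating in~\cite{CGL}. The mixed-characteristic arguments of~\cite{BHT} and~\cite{LL} depend on the Picard number increasing modulo~$p$. The Picard number of a smooth complete intersection of dimension at least three is one in every characteristic. In our argument, the new feature that appears modulo~$p$ is a node on a curve of degree three or four.

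\section{Nodal Curves in Complete Intersections}\label{ci_sec}

\subsection{Preliminaries}\label{prelim_subs}

If $f$ is a loop in a smooth variety~$X$ over a field, there is an exact sequence
$$0\lra T_\Si\lra f^*TX\lra N_f\lra T^1\lra0.$$
The sheaf $T_\Si=\nu_*T_{\bP^1}(-0-\infty)$ has $h^0=1$ and $h^1=0$. Sections of $N_f$ correspond to vectors fixed by~$A$. Therefore,
\begin{equation}\label{h0_e}
h^0(\Si;f^*TX)=1+\dim\big(\ker(A-1)\cap\ker\tau\big).
\end{equation}
This number is~$1$ if $f$ is cyclic. By adjunction, $\deg f^*TX=0$, and so $\chi(\Si;f^*TX)=0$.

Now suppose $X$ is a fiber of a smooth morphism $\cX\lra\A^N$. The normal bundle of $f$ in~$\cX$ is an extension of $\cO^{\oplus N}$ by~$N_f$. Thus, $f$ is also a loop in~$\cX$. We denote the corresponding data by $(\wt V,\wt A,\wt\tau)$. They restrict to $(V,A,\tau)$, and $\wt A$ acts trivially on the $N$-dimensional quotient $\wt V/V$.

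\begin{lmm}\label{three_lmm}
Suppose $f$ is a cyclic loop in a fiber of dimension $n\ge3$, and \eqref{trans_e} holds if $n=3$. Then the covectors $\wt\tau\wt A^{-1}$, $\wt\tau$, and $\wt\tau\wt A$ are linearly independent.
\end{lmm}

If $n\ge4$, their restrictions to~$V$ are already independent. Suppose $n=3$ and the three covectors are dependent. Since $\tau,\tau A$ is a basis of~$V^*$, the span of $\wt\tau$ and $\wt\tau\wt A$ is then two-dimensional and $\wt A$-invariant. Its annihilator is an invariant complement to~$V$ in~$\wt V$. This complement has dimension~$N$, lies in $\ker\wt\tau$, and is fixed pointwise by~$\wt A$. By~\eqref{h0_e} applied to~$\cX$, we obtain $h^0(\Si;f^*T\cX)\ge N+1$, contrary to~\eqref{trans_e}.

\subsection{Proof of Theorem~\ref{ci_thm}}

Let $\A^N$ be the space of tuples~$F$. Let $\cX\subset\bP^{n+c}\times\A^N$ be the set of pairs $(x,F)$ such that $F(x)=0$ and the Jacobian of~$F$ has rank~$c$ at~$x$. The projection $\cX\lra\A^N$ is smooth. Outside a proper closed subset of~$\A^N$, its fiber is the smooth irreducible variety~$X_F$. The integral points of a proper closed subset have density zero. Theorem~\ref{ci_thm} is therefore a consequence of Theorem~\ref{main_thm} and the next proposition.

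\begin{prp}\label{ci_prp}
Some complex fiber of $\cX\lra\A^N$ contains a nondegenerate loop~$f$ such that $h^0(\Si;f^*T\cX)=N$.
\end{prp}

We first choose the curve, and then obtain the equations from a homomorphism on its normal bundle; compare~\cite{CS}. Assume that $d_1\ge\ldots\ge d_c$.
\begin{itemize}
\item If $d_1\ge3$, let $C\subset\bP^{n+c}$ be an irreducible nodal plane cubic. Put $e_1=3$ and $e_j=1$ for $j>1$.
\item If $d_j=2$ for all $j$, then $c=n+1$. Let $C$ be an irreducible nodal curve of bidegree $(2,2)$ on a smooth quadric surface in a linear $\bP^3$. Put $e_1=e_2=2$ and $e_j=1$ for $j>2$.
\end{itemize}
In both cases, $C\cong\Si$ is a complete intersection. Its normal bundle in $\bP^{n+c}$ is
$$\cN=\bigoplus_{j=1}^c\cN_j,\qquad \cN_j=\cO_C(e_j)\oplus\cO_C(1)^{\oplus\rho_j},\qquad \rho_j=d_j-e_j,\qquad \sum_{j=1}^c\rho_j=n-1\ge2.$$

Let $G_1,\ldots,G_{n+c-1}$ be the equations of~$C$, and suppose
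$$\varphi\colon\cN\lra\bigoplus_{j=1}^c\cO_C(d_j)$$
is a surjection. Every section of $\cO_C(d)$ is the restriction of a form. We can thus lift the entries of~$\varphi$ to forms $\varphi_{ji}$ and put $F_j=\sum_i\varphi_{ji}G_i$. The Jacobian of~$F$ has rank~$c$ along~$C$, and the normal bundle of~$C$ in~$X_F$ is $\ker\varphi$. We choose~$\varphi$ in three steps.

{\it Step 1: the summands.}
Let $M_1,\ldots,M_{\rho_j}$ be line bundles of degree zero on~$C$ with trivial tensor product. Their holonomies can be any nonzero numbers with product~$1$. The bundle of homomorphisms from $\bigoplus_iM_i$ to~$\cN_j$ is a sum of line bundles of degree at least~$3$, and so is globally generated. In each fiber, the non-injective homomorphisms have codimension two. A general homomorphism is therefore the inclusion of a subbundle. Comparing determinants gives an exact sequence
\begin{equation}\label{block_e}
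0\lra\bigoplus_{i=1}^{\rho_j}M_i\lra\cN_j\stackrel{\varphi_j}{\lra}\cO_C(d_j)\lra0.
\end{equation}
We can also assume that the projection of $\ker\varphi_j$ to $\cO_C(1)^{\oplus\rho_j}$ is an isomorphism at~$o$. If $\rho_j=0$, we take $\varphi_j$ to be the identity.

{\it Step 2: the eigenvalues.}
Each summand with $\rho_j=1$ has trivial kernel and contributes the eigenvalue~$1$. If there are $k\ge2$ such summands, we separate these eigenvalues as follows. Within this step, index these summands by $j\in\Z/k$.

The kernel of $\varphi_j$ is generated by a section $u_j=(g_j,l_j)$ of $\cO_C(e_j)\oplus\cO_C(1)$. Since $H^1(C;\cN_j)=0$, the connecting homomorphism
$$\delta_j\colon H^0\big(C;\cO_C(d_j)\big)\lra H^1(C;\cO_C)=\C$$
of~\eqref{block_e} is nonzero. It depends only on~$u_j$. The space $H^0(C;\cO_C(d))$ is spanned by products of linear forms. Thus, for general $u_1,\ldots,u_k$, there exist
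$$w_j\in H^0\big(C;\cO_C(d_{j+1}-1)\big)\qquad\hbox{such that}\qquad\delta_{j+1}(w_jl_j)\ne0.$$
Let $\psi$ map each $\cN_j$ to $\cO_C(d_{j+1})$ by $(g,l)\mapsto w_jl$, and put $\varphi'=\bigoplus_{j\in\Z/k}\varphi_j$. For small $\epsilon\in\C$, the homomorphism $\varphi'+\epsilon\psi$ is surjective, and its kernel is trivial on~$\bP^1$.

On $\bP^1$, the section $u_j$ deforms to a section $u_j+\epsilon\eta_j+O(\epsilon^2)$ of this kernel, where $\varphi'\eta_j=-\psi u_j$. The jump $\eta_j(\infty)-\eta_j(0)$ computes the connecting homomorphism, and so equals $\pm\delta_{j+1}(w_jl_j)\,u_{j+1}(o)$. The holonomy of the kernel is therefore
$$1+\epsilon B+O(\epsilon^2),$$
where $B$ is a cyclic permutation matrix with nonzero weights. The eigenvalues $\beta_1,\ldots,\beta_k$ of~$B$ are distinct. The holonomy has eigenvalues $1+\epsilon\beta_i+O(\epsilon^2)$, whose pairwise ratios are nonconstant holomorphic functions of~$\epsilon$. We fix a small~$\epsilon$ for which none of these ratios is a root of unity.

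In the summands with $\rho_j\ge2$, we take the holonomies of the bundles~$M_i$ to be very general subject to having product~$1$. Adding all the summands gives a surjection~$\varphi$. Its kernel~$E$ is trivial on~$\bP^1$. The holonomy of~$E$ has $n-1$ eigenvalues, and no ratio of two of them is a root of unity. In particular, they are distinct.

{\it Step 3: the covector.}
Write $\cN=\cN'\oplus\cN''$, where $\cN''$ is the sum of all the copies of $\cO_C(1)$. The bundle $\cN'$ is the normal bundle of~$C$ in its linear span. Thus, the natural map $\tau\colon\cN|_o\lra T^1$ is nonzero on~$\cN'|_o$. By Step~1, the projection $\pr''\colon E|_o\lra\cN''|_o$ is injective if $\epsilon$ is small.

For a homomorphism $g\colon\cN''\lra\cN'$, let
$$\theta(v',v'')=(v'+gv'',v'').$$
If we replace $\varphi$ by $\varphi\circ\theta^{-1}$, the kernel becomes $\theta(E)\cong E$. Under this isomorphism, the new covector on~$E|_o$ is
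$$\tau+\tau\circ g(o)\circ\pr''.$$
The value $g(o)$ is arbitrary, by global generation. Hence every covector on $E|_o$ is obtained in this way. We choose one that is nonzero on each eigenline of the holonomy. By the Vandermonde determinant, the resulting loop is cyclic. By Step~2, it is nondegenerate.

It remains to compute $h^0(\Si;f^*T\cX)$. Let $e=\deg C$. In the exact sequence
$$0\lra T\cX|_C\lra T\bP^{n+c}|_C\oplus\cO_C^{\oplus N}\lra\bigoplus_{j=1}^c\cO_C(d_j)\lra0,$$
the last map is surjective on global sections, because its second component is the restriction of forms to~$C$. By the Euler sequence, $H^1(C;T\bP^{n+c}|_C)=0$. It follows that
$$h^0(\Si;f^*T\cX)=e(n+c+1)+N-e(d_1+\ldots+d_c)=N.$$
This proves Proposition~\ref{ci_prp}.

\section{Ingredients in Proof of Theorem~\ref{main_thm}}\label{global_sec}

\subsection{The Local Statement}

We say that a smooth variety $X$ over~$\Q_p$ has {\tt property $(D)$} if the $\Q_p$-points of its balanced curves defined over~$\Q_p$ are dense in a nonempty open subset of $X(\Q_p)$. We normalize the Haar measure on $\Z_p^N$ to have total mass one.

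\begin{prp}\label{local_prp}
Suppose $p$ is an odd prime, $\pi\colon Y\lra\A^N_{\Z_p}$ is smooth and quasi-projective of relative dimension $n\ge3$, and $s_0\in\Z_p^N$. Let $f$ be a loop in $Y_{s_0}$, defined over~$\Z_p$, which is cyclic modulo~$p$ and nondegenerate over~$\Q_p$. If $n=3$, assume also that $h^0(\Si_{\Q_p};f^*TY)\le N$. Then there is an open subset
$$G\subset s_0+p\Z_p^N$$
of measure $p^{-N}$ such that $Y_s\otimes\Q_p$ has property~$(D)$ for every $s\in G$.
\end{prp}

The fibers over points of~$G$ need not contain a loop in characteristic zero. They only share their reduction with~$Y_{s_0}$.

\subsection{Counting Residue Classes}

We now deduce Theorem~\ref{main_thm} from Proposition~\ref{local_prp}.

Every morphism $\Si\lra\cX$ has image in a fiber~$X$ of~$\pi$. Thus, $\Mor(\Si,\cX)$ is a scheme over~$\A^N$. By the standard estimate \cite[Theorem~II.1.7]{Ko}, its dimension at the given loop is at least
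$$\chi(\Si;f^*TX)+N=N.$$
Choose an irreducible component over $\overline K$, of dimension $\delta\ge N$, that contains this loop. Give it the reduced structure. Being a cyclic loop is an open condition, and so is~\eqref{trans_e}. The component therefore has a smooth dense affine open subset~$I$ consisting of cyclic loops, which satisfy~\eqref{trans_e} if $n=3$.

For $M\ge1$, let $I_M\subset I$ be the closed subset on which $A^M$ has only one eigenvalue. Since the component contains a nondegenerate loop, $I_M\ne I$ for every~$M$.

The variety $I$ is defined over a finite Galois extension $K'$ of~$\Q$ containing~$K$. After inverting finitely many primes, we can spread out $\pi$ over~$\cO_K$ and $I$ over~$\cO_{K'}$. We can assume that $\pi$ remains smooth and quasi-projective. We can also assume that $I$ is a locally closed subscheme of the scheme of morphisms, consists of cyclic loops, and is smooth with geometrically irreducible fibers of dimension~$\delta$.

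Let $\mathcal P$ be the set of sufficiently large primes that split completely in~$K'$. For each $p\in\mathcal P$, fix an embedding $K'\lra\Q_p$. By the Lang-Weil estimate~\cite{LW},
$$|I(\F_p)|\ge p^\delta/2\ge p^N/2.$$
By~\eqref{h0_e}, the fibers of $I\lra\A^N$ have dimension at most one. They are defined by equations of bounded degree in a fixed affine space, and so have $O(p)$ points over~$\F_p$. Hence the image of $I(\F_p)$ in $\F_p^N$ has at least $\kappa p^{N-1}$ elements, for some $\kappa>0$ independent of~$p$.

Each point of $I(\F_p)$ lifts to a nondegenerate loop over~$\Z_p$. To see this, note that a ratio of two eigenvalues of a matrix of size $n-1$ over~$\Q_p$ has bounded degree over~$\Q_p$. There are only finitely many roots of unity of bounded degree. Let $M$ be a common multiple of their orders. The lifts of a given point form a nonempty open subset of $I(\Q_p)$, which is Zariski dense because $I$ is smooth and geometrically irreducible. Any lift outside~$I_M$ is nondegenerate.

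Proposition~\ref{local_prp} thus applies to at least $\kappa p^{N-1}$ residue classes. We obtain an open subset of $\Z_p^N$ of measure at least $\kappa/p$ over which all fibers have property~$(D)$. It contains a compact open subset $G_p$ of measure at least $\kappa/(2p)$.

For $s\in\cO_K^N$, the condition $s\in G_p$ is a congruence condition modulo a power of a degree-one unramified prime above~$p$. By the Chinese Remainder Theorem, these conditions are independent for distinct~$p$. The elements~$s$ that lie in none of the sets~$G_p$ therefore have upper density at most
$$\prod_{p\in\mathcal P,\ p\le P}\Big(1-\frac{\kappa}{2p}\Big)$$
for every~$P$. By the Chebotarev Density Theorem, $\sum_{p\in\mathcal P}1/p$ diverges, and so the product tends to~$0$. This establishes property~(2) for almost all~$s$.

For almost all $s$, the fiber $X$ is also geometrically irreducible. In this case, (2) implies~(1). Indeed, a nonempty open subset of $X(\Q_p)$ is then Zariski dense, and so the balanced curves are dense over~$\overline\Q_p$. These curves are parametrized by an open subscheme of the Hilbert scheme, which is locally of finite type over~$K$. If all balanced curves over~$\overline K$ were contained in a proper closed subset, the same would hold over every extension of~$\overline K$. This completes the deduction of Theorem~\ref{main_thm}.

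\section{Proof of Proposition~\ref{local_prp}}\label{local_sec}

\subsection{Outline}

Put $r=n-1$. Let $\Si_\infty$ be the infinite chain over~$\F_p$ with components $\Si_j=\bP^1$, $j\in\Z$. Its node $o_j$ joins $\infty\in\Si_j$ to $0\in\Si_{j+1}$. The map $\Si_\infty\lra\Si_{\F_p}$ is an \'etale cover with group~$\Z$.

Let $\wh Y$ be the formal completion of~$Y$ along $f(\Si_{\F_p})$. \'Etale morphisms lift uniquely through nilpotent thickenings. We thus obtain an \'etale $\Z$-cover
$$\wh Y_\infty\lra\wh Y$$
with reduced scheme~$\Si_\infty$. Let $T$ be the deck transformation taking $\Si_j$ to~$\Si_{j+1}$.

\begin{lmm}\label{fibr_lmm}
Let $R=\Z_p[[\sigma_1,\ldots,\sigma_N,x_1,\ldots,x_r]]$. There exist a flat morphism
$$q\colon\wh Y_\infty\lra\Spf R$$
with closed fiber $\Si_\infty$, an automorphism $\Phi$ of $\Spf R$, and an element $t\in R$ such that
\begin{enumerate}
\item[(1)] $\sigma\circ q=\pi-s_0$, $q\circ T^{-1}=\Phi\circ q$, and $\sigma\circ\Phi=\sigma$;
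\item[(2)] the completed local ring of $\wh Y_\infty$ at $o_j$ is $R[[u,v]]/(uv-t_j)$, where $t_j=t\circ\Phi^j$;
\item[(3)] $\Phi(0)=0$ and $t(0)=0$, and the tangent space at $0$ can be identified with $\wt V$ so that $d\Phi|_0=\wt A$ and $dt|_0=\wt\tau$.
\end{enumerate}
\end{lmm}

The $\Z_p$-points of $\Spf R$ form the polydisc $\Delta=(p\Z_p)^{N+r}$. For $s\in s_0+p\Z_p^N$, let
$$\Delta_s=\{\sigma=s-s_0\}\cong(p\Z_p)^r.$$
This slice is preserved by~$\Phi$. We call a point $z\in\Delta_s$ {\tt admissible} if it is not periodic under~$\Phi$ and there are integers $a<0<b$ such that
\begin{equation}\label{adm_e}
t_a(z)=t_b(z)=0,\qquad t_j(z)\ne0~~\hbox{if}~~a<j<b,\qquad (dt_a\wedge dt_b)\big|_{T_z\Delta_s}\ne0.
\end{equation}

\begin{lmm}\label{curve_lmm}
If $z\in\Delta_s$ is admissible, there is a balanced curve $\Gamma_z\subset Y_s\otimes\Q_p$ defined over~$\Q_p$. It contains the image of every $\Z_p$-point of $q^{-1}(z)$ that reduces to a point of $\Si_0$ other than a node.
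\end{lmm}

\begin{lmm}\label{dyn_lmm}
There is an open subset $G\subset s_0+p\Z_p^N$ of measure $p^{-N}$ such that, for every $s\in G$, the admissible points are dense in a nonempty open subset $U$ of~$\Delta_s$.
\end{lmm}

These three lemmas imply Proposition~\ref{local_prp}. Let $s\in G$, and let $y$ be the point $1\in\Si_0$. The $\Z_p$-points of $Y_s$ that reduce to the image of~$y$ form an open subset of $Y_s(\Q_p)$. Each lifts uniquely to a point of $\wh Y_\infty$ that reduces to~$y$. Since $q$ is smooth at~$y$, this open subset is homeomorphic to $p\Z_p\times\Delta_s$, with $q$ the second projection. By Lemma~\ref{curve_lmm}, $p\Z_p\times\{z\}$ lies on a balanced curve whenever $z$ is admissible. By Lemma~\ref{dyn_lmm}, such points are dense in $p\Z_p\times U$.

\subsection{Proof of Lemma~\ref{fibr_lmm}}

By the normalization sequence, the cohomology of $\cO_{\Si_\infty}$ is that of the two-term complex
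$$\prod_{j\in\Z}\F_p\lra\prod_{j\in\Z}\F_p,\qquad(a_j)\mapsto(a_{j+1}-a_j).$$
Therefore,
\begin{equation}\label{coh_e}
H^0(\Si_\infty;\cO)=\F_p\qquad\hbox{and}\qquad H^1(\Si_\infty;\cO)=0.
\end{equation}
Furthermore, a vector bundle on $\Si_\infty$ that is trivial on each component is trivial, since a frame can be extended one component at a time.

Let $\cI$ be the ideal of $\Si_\infty$ in~$\wh Y_\infty$. It is locally generated by a regular sequence of length $1+N+r$. Define the functions $\sigma_i$ on $\wh Y_\infty$ to be the components of $\pi-s_0$. The classes of $p,\sigma_1,\ldots,\sigma_N$ span a trivial subbundle of $\cI/\cI^2$. The quotient is the pull-back of the conormal bundle of the loop in the fiber over~$\F_p$. It follows that $\cI/\cI^2$ is trivial, with a frame of the form
$$p,~\sigma_1,\ldots,\sigma_N,~\bar x_1,\ldots,\bar x_r.$$

Each sheaf $\cI^k/\cI^{k+1}=\textnormal{Sym}^k(\cI/\cI^2)$ is trivial as well. By~\eqref{coh_e}, its first cohomology vanishes. The sections $\bar x_i$ therefore lift, order by order, to global functions $x_i$ on~$\wh Y_\infty$. The monomials of degree~$k$ in $p,\sigma,x$ form a basis of $H^0(\cI^k/\cI^{k+1})$. If $\mathfrak m$ is the maximal ideal of~$R$, induction on~$k$ gives
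$$R/\mathfrak m^k\cong H^0(\cO/\cI^k),\qquad\hbox{and hence}\qquad R\cong H^0(\wh Y_\infty;\cO).$$
This defines $q$. It is flat, with closed fiber~$\Si_\infty$, because $(p,\sigma,x)$ is a regular sequence generating~$\cI$. The action of $T^{-1}$ on global functions defines~$\Phi$. This proves~(1).

The completed local ring of a flat family of curves at a split node has the form $R[[u,v]]/(uv-t)$ for some $t\in\mathfrak m$; see \cite[2.23]{dJ}. We define $t$ using the node~$o_0$. Since $T^{-j}$ takes $o_j$ to~$o_0$ and covers~$\Phi^j$, we obtain~(2).

Let $\wh C_\infty\subset\wh Y_\infty$ be the preimage of $f(\Si_{\Z_p})$. By~\eqref{coh_e}, every global function on $\wh C_\infty$ is a constant in~$\Z_p$. The functions $\sigma_i$ vanish on it. After subtracting constants in $p\Z_p$, we can assume that the functions $x_i$ vanish on it too. Then $\wh C_\infty\subset q^{-1}(0)$. Both are flat over~$\Z_p$ and have the same closed fiber, and so they are equal.

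Since $\wh C_\infty$ is $T$-invariant, $\Phi(0)=0$. Since its nodes persist over~$\Z_p$, $t(0)=0$. The differential $dq$ trivializes its normal bundle. This identifies the tangent space at~$0$ with the space of sections of that bundle, and hence with its fiber $\wt V$ at~$o_0$. The section with value $w$ at~$o_0$ has value $\wt Aw$ at~$o_1$. Thus, $d\Phi|_0=\wt A$. The first-order deformation of the node $o_0$ in the direction~$w$ is $uv=\epsilon\,dt(w)$. Thus, $dt|_0=\wt\tau$, after rescaling $\wt\tau$ by a unit.

\subsection{Proof of Lemma~\ref{curve_lmm}}

Let $a$ and $b$ be as in~\eqref{adm_e}. The fiber $q^{-1}(z)$ is a flat $p$-adic formal curve with closed fiber~$\Si_\infty$. At $o_a$ and~$o_b$, its completed local ring is $\Z_p[[u,v]]/(uv)$. Blowing up the singular sections through these two points separates the branches. Let $\wh\Gamma$ be the resulting connected component with closed fiber
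$$\Si_{a+1}\cup\ldots\cup\Si_b.$$
It is a closed formal subscheme of~$\wh Y_\infty$, and it is proper and flat over~$\Z_p$.

The pull-back of an ample line bundle on~$Y$ is ample on the closed fiber of~$\wh\Gamma$. By Grothendieck's algebraization theorems \cite[5.4.1, 5.4.5]{EGA}, $\wh\Gamma$ and its map to $Y_s$ come from a projective curve $\Gamma$ over~$\Z_p$ and a morphism $\Gamma\lra Y_s$. This morphism is unramified, because it is unramified along the closed fiber.

Since $t_j(z)\ne0$ for $a<j<b$, the generic fiber $\Gamma_z$ of~$\Gamma$ is smooth. It is geometrically connected of genus zero. It contains all the $\Z_p$-points described in the lemma, since $a+1\le0\le b$. In particular, $\Gamma_z\cong\bP^1_{\Q_p}$.

Suppose two distinct geometric points of $\Gamma_z$ have the same image in~$Y_s$. They define points of $\wh Y_\infty$, with values in the ring of integers of a finite extension of~$\Q_p$, that have the same image in~$\wh Y$. They therefore differ by $T^j$ for some $j\ne0$. Both lie over~$z$, and so $\Phi^j(z)=z$. This is impossible, because $z$ is not periodic. Thus, $\Gamma_z$ is embedded.

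We next compute the normal bundle $\cN_\Gamma$ of $\wh\Gamma$ in the slice $\{\sigma=s-s_0\}$ of~$\wh Y_\infty$. The differential of~$q$ gives a homomorphism
$$\cN_\Gamma\lra\cO_{\wh\Gamma}^{\oplus r}.$$
It is an isomorphism away from the two end sections, since $\wh\Gamma$ agrees with $q^{-1}(z)$ there.

The covector $\tau A^a$ is nonzero modulo~$p$. We can therefore choose coordinates $(t_a,x_2',\ldots,x_r')$ on the slice of $\Spf R$, centered at~$z$. Near $o_a$, the slice of $\wh Y_\infty$ has coordinates $(u,v,x_2',\ldots,x_r')$, in which
$$q=(uv,x_2',\ldots,x_r')\qquad\hbox{and}\qquad\wh\Gamma=\{v=x_2'=\ldots=x_r'=0\}.$$
The above homomorphism is then $\textnormal{diag}(u,1,\ldots,1)$. The same description applies at~$o_b$. Hence $\cN_\Gamma$ is the subsheaf of $\cO^{\oplus r}$ consisting of the sections annihilated by $dt_a$ at the first end and by $dt_b$ at the second.

By Grothendieck's existence theorem, this description also holds on~$\Gamma$. The two ends are distinct points of~$\Gamma_z$, and the two covectors are independent over~$\Q_p$ by~\eqref{adm_e}. The normal bundle of $\Gamma_z$ is therefore $\cO^{\oplus(r-2)}\oplus\cO(-1)^{\oplus2}$, as required.

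\subsection{Proof of Lemma~\ref{dyn_lmm}}

We use the following case of \cite[Theorem~1]{P}. Let $\Z_p\langle w\rangle$ be the ring of power series in $w=(w_1,\ldots,w_d)$ whose coefficients lie in $\Z_p$ and tend to~$0$. If $p$ is odd and $g\in\Z_p\langle w\rangle^d$ is congruent to $w$ modulo~$p$ coefficientwise, then there is an element of $\Z_p\langle w,c\rangle^d$ whose value at each integer $c\ge0$ is the iterate~$g^c$.

{\it Step 1: a flow.}
Let $m$ be the order of $\wt A$ modulo~$p$. Since $\Phi(0)=0$, the series $p^{-1}\Phi(pw)$ has components in $\Z_p\langle w\rangle$ and is congruent to $\wt Aw$ modulo~$p$. The quoted theorem thus applies to its $m$-th iterate. We obtain an analytic family of maps
$$\Psi_c\colon\Delta\lra\Delta,\quad c\in\Z_p,\qquad\hbox{with}\qquad\Psi_c=\Phi^{mc}\quad\forall~c\in\Z_{\ge0}.$$
The nonnegative integers are dense in~$\Z_p$. By continuity, $\Psi_{c+c'}=\Psi_c\circ\Psi_{c'}$, and so $\Psi_c=\Phi^{mc}$ for all $c\in\Z$. For the same reason, each $\Psi_c$ commutes with~$\Phi$, preserves~$\sigma$, and fixes~$0$, and
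$$d\Psi_c|_0=\exp\big(c\log\wt A^m\big).$$

Let $\xi=\partial_c\Psi_c|_{c=0}$ be the vector field generating this flow, and put
$$h=dt(\xi).$$
The function $h$ is given by a power series that converges on~$\Delta$. Since $\xi(0)=0$,
$$dh|_0=\wt\tau\log\wt A^m.$$
This covector is not a multiple of~$\wt\tau$. Otherwise, restriction to~$V$ would give $\tau\log A^m=\mu\tau$ for some~$\mu$. The operator $\log A^m$ commutes with~$A$, and the covectors $\tau A^j$ span~$V^*$. Thus, $\log A^m$ would be scalar, and so would its exponential~$A^m$. This contradicts nondegeneracy.

{\it Step 2: the set $G$.}
For $\varepsilon=\pm1$, let
$$Z_\varepsilon=\{t=t_\varepsilon=0\}\subset\Delta.$$
The covectors $\tau$ and $\tau A^\varepsilon$ are independent modulo~$p$. Hence $(\sigma,t,t_\varepsilon)$ extends to a system of coordinates $(\sigma,t,t_\varepsilon,x_3',\ldots,x_r')$ on $\Spf R$. In particular, $Z_\varepsilon$ is a polydisc with coordinates $(\sigma,x_3',\ldots,x_r')$.

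If $h$ vanished on both $Z_1$ and~$Z_{-1}$, we would have
$$dh|_0\in\Span\big(\wt\tau,\wt\tau\wt A\big)\cap\Span\big(\wt\tau,\wt\tau\wt A^{-1}\big)=\Span(\wt\tau),$$
where the equality holds by Lemma~\ref{three_lmm}. This contradicts Step~1. We fix $\varepsilon$ such that $h$ is not identically zero on~$Z_\varepsilon$, and put
$$G=\big\{s\in s_0+p\Z_p^N\colon~h\not\equiv0~\hbox{on}~Z_\varepsilon\cap\Delta_s\big\}.$$
This set is open. Its complement lies in the zero set of a nonzero convergent power series in~$\sigma$, and so has measure zero.

From now on, we fix $s\in G$ and restrict all functions and differentials to~$\Delta_s$. The set $L=\{t=0\}\subset\Delta_s$ is a polydisc of dimension $r-1$, and $h|_L$ is a nonzero convergent power series. Its zero set is therefore nowhere dense and of measure zero in~$L$.

{\it Step 3: the times at which an orbit meets $L$.}
Let $J=\{0,\ldots,m-1\}\times\Z_p$. For $\gamma=(i,c)\in J$, put
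$$t_\gamma=t\circ\Phi^i\circ\Psi_c.$$
We identify an integer $j=i+mc$ with $(i,c)\in J$. This is consistent with the notation~$t_j$. The set
$$W=\big\{(\gamma,z)\in J\times\Delta_s\colon~t_\gamma(z)=0\big\}$$
is a compact analytic manifold of dimension~$r$. Indeed, $(\gamma,z)\mapsto(\gamma,\Phi^i\Psi_cz)$ identifies it with $J\times L$. We have
\begin{equation}\label{time_e}
\partial_ct_\gamma(z)=dt_\gamma(\xi)|_z=h\big(\Phi^i\Psi_cz\big).
\end{equation}
The projection $\pr\colon W\lra\Delta_s$ is a local isomorphism wherever this number is nonzero. By Step~2, the remaining points form a compact subset of~$W$ of measure zero. Since $\pr$ is locally Lipschitz and the dimensions agree, their image is a compact subset of~$\Delta_s$ of measure zero. The regular values of~$\pr$ are thus open and dense.

Choose $z\in Z_\varepsilon\cap\Delta_s$ with $h(z)\ne0$. Then $\pr$ is a local isomorphism at $(0,z)$. Every point $z'$ near~$z$ therefore has a preimage $(\gamma',z')$ near $(0,z)$. By Step~2, we can choose such a point with
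$$t_\varepsilon(z')=0\qquad\hbox{and}\qquad h(\Phi^\varepsilon z')\ne0.$$
The map $\pr$ is then a local isomorphism at both $(\gamma',z')$ and $(\varepsilon,z')$. If $z'$ is close enough to~$z$, the covectors $dt_{\gamma'}$ and $dt_\varepsilon$ are independent at~$z'$. Every point near~$z'$ also has two preimages with these properties.

Take a regular value near $z'$ and a small neighborhood $U$ of it. Since $W$ is compact, $\pr^{-1}(U)$ is the union of finitely many analytic graphs
$$z\mapsto\big(i_\alpha,c_\alpha(z)\big)\in J,\qquad\alpha=1,\ldots,k.$$
We differentiate the identity $t_{(i_\alpha,c_\alpha(z))}(z)=0$ and use~\eqref{time_e}. This shows that, for $\gamma=(i_\alpha,c_\alpha(z))$,
\begin{equation}\label{dc_e}
dt_\gamma|_z\in\Q_p^*\cdot dc_\alpha|_z\qquad\hbox{and}\qquad dc_\alpha(\xi)=-1.
\end{equation}
We can number the graphs so that $dc_1\wedge dc_2$ vanishes nowhere on~$U$.

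By~\eqref{dc_e}, $\xi$ does not vanish on~$U$. It follows that no point of~$U$ is periodic. Indeed, $\Phi^j(z)=z$ with $j\ne0$ would give $\Psi_c(z)=z$ for all $c\in j\Z$, and hence $\xi(z)=0$.

{\it Step 4: admissible points.}
After replacing $U$ by a nonempty open subset, we can assume that each pair $\alpha\ne\beta$ is of one of two kinds:
\begin{enumerate}
\item[(i)] $c_\alpha-c_\beta$ is constant on $U$;
\item[(ii)] $dc_\alpha-dc_\beta$ vanishes nowhere on $U$.
\end{enumerate}
In case~(ii), $dc_\alpha$ and $dc_\beta$ are everywhere independent, because both take the value $-1$ on~$\xi$.

In case~(i), the number $i_\beta-i_\alpha+m(c_\beta-c_\alpha)$ is a constant in~$\Z_p$. Let $\ell$ be a positive integer that exceeds the ordinary absolute value of each of these finitely many constants that lies in~$\Z$. The zero set of each $t_j$ is nowhere dense. Shrinking $U$ once more, we can assume that
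\begin{equation}\label{long_e}
t_j(z)\ne0\qquad\forall~z\in U,~~-\ell\le j\le\ell.
\end{equation}

The map $(c_1,c_2)\colon U\lra\Z_p^2$ is a submersion and is therefore open. The set $\Z_{<0}\times\Z_{>0}$ is dense in~$\Z_p^2$, and so its preimage is dense in~$U$. We claim that every point $z$ of this preimage is admissible.

The sequence $t_j(z)$ vanishes at the negative integer $i_1+mc_1(z)$ and at the positive integer $i_2+mc_2(z)$. Let $a$ be the largest negative integer, and $b$ the smallest positive integer, at which it vanishes. By~\eqref{long_e}, $t_0(z)\ne0$ and $b-a>2\ell$. The points $(a,z)$ and $(b,z)$ of~$W$ lie on two distinct graphs, say $\alpha$ and~$\beta$, and
$$i_\beta-i_\alpha+m\big(c_\beta(z)-c_\alpha(z)\big)=b-a.$$
By the choice of~$\ell$, this pair is of kind~(ii). By~\eqref{dc_e}, $dt_a$ and $dt_b$ are independent at~$z$. Thus, \eqref{adm_e} holds, and $z$ is admissible. This completes the proof of Lemma~\ref{dyn_lmm}, and with it the proofs of Theorems~\ref{main_thm} and~\ref{ci_thm}.

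\end{document}
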